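\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\SG}{\mathfrak S}
\newcommand{\bj}{\mathbf j}
\newcommand{\E}{\mathbb E}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf Almost every prime}\\[5pt]
{\Large\bf is two digits away from another prime}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
\vskip 5pt\noindent
We prove that, in every base, almost every prime $p$ becomes another prime when two suitable digits are interchanged, and that the number of such interchanges is typically of order $\log p$. Changing one digit is known to fail for a positive proportion of the primes. We also prove that, in a large base, covering systems cannot produce widely digitally delicate primes unless a value of a cyclotomic polynomial has abnormally many prime factors.

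\section{Introduction}

At the end of a paper published in 2011, T.~Tao \cite{tao} took up the following question, which we put in our own words.
\begin{quote}
\textit{Are there many primes that become composite whenever one or two of their digits are changed?}
\end{quote}
For a single digit, the question goes back to M.~S.~Klamkin \cite{klamkin} in 1978. A prime is \textit{digitally delicate} if every change of one digit makes it composite. The least example in base $10$ is $294001$. It does not withstand two changes, since interchanging its third and fifth digits gives the prime $290041$.

In 1979, P.~Erd\H{o}s \cite{erdos} proved that there are infinitely many digitally delicate primes. Tao \cite{tao} proved that in every base they make up a positive proportion of the primes, and his theorem allows any change within a block of digits of bounded length. In 2016, J.~Hopper and P.~Pollack \cite{hp} allowed a bounded number of digits to be appended at either end as well. A prime is \textit{widely digitally delicate} if it is still delicate when its leading zeros count as digits. In base $10$, M.~Filaseta and J.~Southwick \cite{fs} obtained a positive proportion of such primes, Filaseta and J.~Juillerat \cite{fj} obtained a whole arithmetic progression of them and hence arbitrarily many consecutive ones, and J.~Grantham \cite{grantham} found an explicit example.

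For two digits, Tao expected only finitely many examples in a large base. He left open the possibility that, especially in a small base, congruences might account for every change of two digits throughout an arithmetic progression of primes. Our main result excludes this possibility, along with any other source of a positive proportion of examples. Fix a base $b\ge2$, and let $D(p)$ be the number of primes other than $p$ that arise from $p$ by interchanging two digits.

\begin{theorem}\label{main}
For every $b\ge 2$ and $\varepsilon>0$, there are constants $c_1,c_2>0$ such that, for all sufficiently large $x$, we have
\[
c_1\log x\le D(p)\le c_2\log x
\]
for all but at most $\varepsilon\pi(x)$ primes $p\le x$. In particular, the primes that become composite under every change of two digits have density $0$ in the set of primes.
\end{theorem}

By Tao's theorem, two digits cannot be replaced by one, and the two positions cannot be kept a bounded distance apart. For $b=2$, it follows that almost every prime is of the form $q+2^i-2^j$ with $q$ prime and $i\ne j$.

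The closest earlier result that we know is due to M.~Shi, F.~Luca and P.~Sol\'e \cite{sls}, who showed that infinitely many pairs of primes differ in at most two digits. They used the sphere-packing bound: a set of integers in $[0,b^n)$, any two of which differ in at least three digits, has at most $b^n/(1+n(b-1))$ elements. This limits the primes in Tao's question to a proportion of about $(\log b)/(b-1)$ of the primes below $b^n$. It cannot give density $0$, because single-error-correcting codes with $\gg_b b^n/n$ elements exist. We show that no code of this size consists of primes.

\begin{theorem}\label{dense}
For all integers $b\ge2$ and $r\ge1$ and every $\varepsilon>0$, there are $c>0$ and $x_0$ with the following property. Let $x\ge x_0$, and let $\mathcal P$ be any set of primes not exceeding $x$. Then all but at most $\varepsilon\pi(x)$ primes $p\in\mathcal P$ have at least $c\log x$ digits equal to $1$, each of which can be interchanged with any one of at least $r$ zero digits of $p$ to give another element of $\mathcal P$.
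\end{theorem}

For example, Theorem~\ref{dense} and \cite{fs} imply that almost every widely digitally delicate prime in base $10$ is one interchange away from another widely digitally delicate prime.

The proof uses the sieve weights of J.~Maynard \cite{maynard} and Tao. As in work of D.~Goldston, J.~Pintz and C.~Y{\i}ld{\i}r{\i}m \cite{gpy}, we sum the weights over many tuples. Such weights ordinarily show that some primes have close neighbors, and say nothing about a typical prime. The new point is that, in the digit problem, a prime $p$ lies in about $\log p$ nearly independent families of tuples, so that almost all primes receive nearly the same total weight. We prove this by a variance estimate against a sieve majorant, in the spirit of B.~Green and Tao \cite{gt}. No information on primes in arithmetic progressions is used, which is why $\mathcal P$ can be arbitrary.

We also consider the question in \cite{fj} of whether widely digitally delicate primes exist in every base. Filaseta and Juillerat were doubtful, in view of the work of R.~Hough \cite{hough} and of P.~Balister, B.~Bollob\'as, R.~Morris, J.~Sahasrabudhe and M.~Tiba \cite{bbmst} on covering systems. The next theorem supports their doubt.

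\begin{theorem}\label{cover}
There is an absolute constant $b_0$ with the following property. Let $b\ge b_0$, and let $A$ and $B$ be coprime positive integers such that $\gcd(B+db^k,A)>1$ for all $d\in\{1,\dots,b-1\}$ and all sufficiently large $k$. Then there is an $m>b^{1/10}$ such that $b$ has order $m$ modulo more than $\exp(\sqrt{\log m}\,)$ prime divisors of $A$.
\end{theorem}

All of these primes divide the cyclotomic value $\Phi_m(b)$, whereas a typical integer of that size has only $O(\log m)$ prime factors. We therefore expect the covering method to fail in every large base.

We do not settle the two open problems stated in \cite{fj}. To conclude from Theorem~\ref{cover} that a large base has no widely digitally delicate primes, one would need two unproved statements: that such factorizations do not occur, and that $p+db^k$ can be composite for all large $k$ only because of a covering (cf.~\cite{ffk}). We show in Section~4 that some information on factorizations is unavoidable. C.~Pomerance's request for infinitely many primes that are not digitally delicate in base $10$ also remains open. Theorem~\ref{main} answers its two-digit form, for almost all primes and in every base.

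\section{The first steps of the proof}

Fix $b$, $r$ and $\varepsilon$. We will choose, in this order, an integer $k$ together with a function $F$, a small $\eta>0$, a large integer $w$, and a small $\kappa>0$. Then $x$ tends to infinity. Unless we say otherwise, implied constants and terms $o(1)$ may depend on $b,k,F,\eta,w$, but not on $\kappa$ or $\mathcal P$. The letters $p$, $q$ and $\rho$ denote primes, $P(n)$ is the largest prime factor of $n$, and $\omega(n)$ is the number of distinct prime factors of $n$. Put
\[
L=\log x,\qquad R=x^{1/20},\qquad X=\frac{x}{\log R}.
\]

\begin{definition}
A smooth, compactly supported function $H:\mathbb R^m\to\mathbb R$ has \emph{level} $\lambda$ if $H(t)=0$ whenever $t\in[0,\infty)^m$ and $t_1+\dots+t_m>\lambda$. For such $H$, put
\[
\Lambda_H(n_1,\dots,n_m)=\sum_{d_1\mid n_1,\dots,d_m\mid n_m}\mu(d_1)\cdots\mu(d_m)\,
H\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_m}{\log R}\Big)
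\]
and $I(H)=\int_{[0,\infty)^m}(\partial_1\cdots\partial_mH)^2$.
\end{definition}

A product of sums $\Lambda_H$ is again such a sum, attached to the tensor product of the functions, and the levels add.

\begin{lemma}\label{may}
For every $K>0$, there are $k\ge2$ and a symmetric $F:\mathbb R^k\to\mathbb R$ of level $1$ such that $G(t_2,\dots,t_k)=F(0,t_2,\dots,t_k)$ satisfies
\[
kI(G)>KI(F)>0.
\]
\end{lemma}

\begin{proof}
Maynard \cite[Proposition 4.3 and its proof]{maynard} constructs, for every large $k$, a bounded symmetric function $\Psi$, supported on the simplex $\{u\in[0,\infty)^k:\sum u_a\le1\}$, with
\[
k\int\Big(\int\Psi\,du_1\Big)^2du_2\cdots du_k>(\log k-2\log\log k-2)\int\Psi^2>0.
\]
Take $k$ so large that the factor on the right exceeds $K$. Both sides are continuous on $L^2$ of the simplex, so we may take $\Psi$ smooth, symmetric and supported in its interior. Let $\chi$ be smooth, with $\chi=1$ on $[0,\infty)$ and $\chi=0$ on $(-\infty,-1]$, and put
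\[
F(t)=\chi(t_1)\cdots\chi(t_k)\int_{t_1}^\infty\!\!\cdots\int_{t_k}^\infty\Psi(u)\,du.
\]
For nonnegative arguments, $\partial_1\cdots\partial_kF=\pm\Psi$ and $\partial_2\cdots\partial_kG=\pm\int\Psi\,du_1$. The lemma follows.
\end{proof}

We will use only digits whose positions are multiples of a highly divisible number. Let $w\ge8k^2$, and put
\[
M=\operatorname{lcm}(1,\dots,w),\qquad g=b^M,\qquad W=b(g-1),
\]
\[
\ell=\Big\lfloor\frac{L}{3\log g}\Big\rfloor,\qquad Q=g^{\ell+1}(g-1),\qquad \beta=\frac{W}{\varphi(W)\log R}.
\]
By Fermat's little theorem, every prime up to $w$ divides $W$. Also, $W\mid Q$, these two numbers have the same prime factors, and $g^i\equiv g^j\pmod W$ for $i,j\ge1$. For large $x$, we have $g^\ell\le x^{1/3}$, $Q\le x^{1/2}$ and $\beta\ell\asymp1$.

Let $\mathcal H$ be a set of $s<2k$ integers, occupying $n_q$ residue classes modulo $q$. Define
\[
\SG(\mathcal H)=\prod_{q\nmid W}\Big(1-\frac{n_q}q\Big)\Big(1-\frac1q\Big)^{-s},
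\qquad
\psi(h)=\prod_{q\mid h,\ q\nmid W}\Big(1+\frac1q\Big)\quad(h\neq0).
\]
Each factor of $\SG(\mathcal H)$ lies between $1-s^2/q^2$ and $1+2s/q$, and it is at most $1$ if $n_q=s$. Hence
\begin{equation}\label{sing}
\frac12\le1-\frac{4k^2}{w}\le\SG(\mathcal H)\le\prod_{h,h'\in\mathcal H,\ h<h'}\psi(h'-h)^{4k}.
\end{equation}

The next lemma is proved by the Fourier method of \cite[Appendix D]{gt} and \cite[Section 4]{polymath}. We give the proof because we need uniformity in large shifts.

\begin{lemma}\label{corr}
Let $H:\mathbb R^m\to\mathbb R$ have level $6$, let $s<2k$, and let $\sigma$ map $\{1,\dots,m\}$ onto $\{1,\dots,s\}$. There is a constant $c(H,\sigma)$ such that
\[
\sum_{\substack{1\le n\le x\\ n\equiv n_0\ (\mathrm{mod}\ Q)}}\Lambda_H(n+h_{\sigma(1)},\dots,n+h_{\sigma(m)})
=\big(c(H,\sigma)+o(1)\big)\,\SG(\mathcal H)\,\beta^s\,\frac xQ,
\]
uniformly for sets $\mathcal H=\{h_1,\dots,h_s\}$ of $s$ integers in $[-x,x]$ and for $n_0$ with every $n_0+h_v$ coprime to $W$. If the summand is $\Lambda_{H_0}(n+h_1,\dots,n+h_s)^2$, with $H_0$ of level $3$, then the constant is $I(H_0)$.
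\end{lemma}

\begin{proof}
Only divisors $d_a$ coprime to $W$ occur. For such a tuple $\mathbf d$, let $\gamma(\mathbf d)$ be the density of the integers $n$ with $d_a\mid n+h_{\sigma(a)}$ for all $a$. The number of these $n$ in our sum is $\gamma(\mathbf d)x/Q+O(1)$. There are $O(x^{0.31})$ tuples with $d_1\cdots d_m\le R^6$, so the terms $O(1)$ are negligible.

Fourier inversion, applied to $e^{t_1+\dots+t_m}H(t)$, gives a Schwartz function $\vartheta$ with
\[
H(t)=\int_{\mathbb R^m}\vartheta(\xi)\exp\Big(-\sum_a t_a(1+\mathrm i\xi_a)\Big)\,d\xi.
\]
Put $z_a=(1+\mathrm i\xi_a)/\log R$. The main term is $x/Q$ times
\begin{equation}\label{euler}
\int_{\mathbb R^m}\vartheta(\xi)\prod_{q\nmid W}E_q\,d\xi,
\qquad
E_q=\frac1q\sum_{n=1}^{q}\ \prod_{a:\ q\mid n+h_{\sigma(a)}}(1-q^{-z_a}).
\end{equation}
The expanded product is bounded absolutely by $\prod_q(1+2^mq^{-1-1/\log R})\ll L^{2^m}$. This justifies the interchange of sum and integral. It also shows that the range $|\xi|>L^{1/2}$ contributes less than any fixed negative power of $L$.

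Suppose $|\xi|\le L^{1/2}$. Let $\mathcal B$ run through the nonempty subsets of $\{1,\dots,m\}$ on which $\sigma$ is constant, and put
\[
z_{\mathcal B}=\sum_{a\in\mathcal B}z_a,\qquad \epsilon_{\mathcal B}=(-1)^{|\mathcal B|+1},\qquad
Z_q=\prod_{\mathcal B}(1-q^{-1-z_{\mathcal B}})^{\epsilon_{\mathcal B}}.
\]
Note that $\sum_{\mathcal B}\epsilon_{\mathcal B}=s$. If $n_q=s$, then $E_q=1-\sum_{\mathcal B}\epsilon_{\mathcal B}q^{-1-z_{\mathcal B}}$, and so $E_q/Z_q=1+O(q^{-2})$. For the remaining $O(L)$ primes, $E_q/Z_q=1+O(1/q)$. Thus the primes $q>L^2$ contribute a factor $1+O(1/L)$ to $\prod E_q/Z_q$, and the same is true for $\SG(\mathcal H)$. For $q\le L^2$ with $q\nmid W$, the inequalities $|q^{-z_a}-1|\le|z_a|\log q$ and $n_q\le q/2$ give
\[
\frac{E_q}{Z_q}=\Big(1-\frac{n_q}q\Big)\Big(1-\frac1q\Big)^{-s}\Big(1+O\Big(\frac{\log q}{qL^{1/2}}\Big)\Big).
\]
Therefore $\prod_{q\nmid W}E_q/Z_q=(1+O(L^{-1/3}))\SG(\mathcal H)$. The pole of $\zeta$ at $1$ gives
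\[
\prod_{q\nmid W}Z_q=\big(1+O(L^{-1/2})\big)\beta^s\mathcal K(\xi),\qquad
\mathcal K(\xi)=\prod_{\mathcal B}\Big(\sum_{a\in\mathcal B}(1+\mathrm i\xi_a)\Big)^{\epsilon_{\mathcal B}}.
\]
Since $\mathcal K$ has polynomial growth and $\SG(\mathcal H)\ge1/2$, substitution in \eqref{euler} proves the formula with $c(H,\sigma)=\int\vartheta\mathcal K$.

For a square, $\vartheta(\xi,\xi')=\vartheta_0(\xi)\vartheta_0(\xi')$, where $\vartheta_0$ corresponds to $H_0$, and
\[
\mathcal K(\xi,\xi')=\prod_{v=1}^s\frac{(1+\mathrm i\xi_v)(1+\mathrm i\xi'_v)}{2+\mathrm i\xi_v+\mathrm i\xi'_v}.
\]
Differentiating the integral for $H_0$ once in each variable, squaring, and integrating over $[0,\infty)^s$ gives $I(H_0)=\int\vartheta\mathcal K$.
\end{proof}

We will need $\SG$ to be close to $1$ on average. Boundedness of averages like the next one goes back to N.~P.~Romanoff \cite{romanoff} and Erd\H{o}s, and is used in \cite{hp}. Our choice of $g$ brings the bound close to $1$.

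\begin{lemma}\label{rom}
Let $C\ge1$ and $\eta>0$. If $w$ is sufficiently large in terms of $b$, $C$ and $\eta$, then for all large $x$ and all integers $h$ with $|h|\le x$,
\[
\sum_{1\le j\le\ell,\ g^j\ne h}\psi(g^j-h)^C\le(1+\eta)\ell.
\]
\end{lemma}

\begin{proof}
Put $C'=2^C$, so that $(1+1/q)^C\le1+C'/q$. The prime factors of $g^j-h$ exceeding $L^2$ contribute a factor $1+O(1/L)$. For $d$ coprime to $W$, let $e(d)$ be the order of $g$ modulo $d$. At most $\ell/e(d)+1$ values of $j$ satisfy $d\mid g^j-h$. Hence the sum is at most
\[
(1+o(1))\Big(\ell T+\prod_{q\le L^2}\Big(1+\frac{C'}q\Big)\Big),
\qquad
T=\sum_{\gcd(d,W)=1}\frac{\mu(d)^2\,(C')^{\omega(d)}}{d\,e(d)}.
\]
The product is $o(\ell)$, so it suffices to show that $T\to1$ as $w\to\infty$. In the rest of this proof, implied constants depend only on $b$ and $C$.

Every prime $q\nmid W$ has $e(q)>1$. Let $Y_\rho$ be the sum of $1/q$ over those with $P(e(q))=\rho$. The number $e(d)$ is divisible by the product of the distinct primes among the $P(e(q))$ with $q\mid d$. Thus
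\begin{equation}\label{Tbound}
1\le T\le\prod_\rho\Big(1+\frac{\exp(C'Y_\rho)-1}{\rho}\Big).
\end{equation}
Put $z=\max(\rho,w)$, and let $\rho^a$ be the least power of $\rho$ not dividing $M$, so that $z\le\rho^a\le z^2$. If $q$ is counted in $Y_\rho$ and $b$ has order $m$ modulo $q$, then $e(q)=m/\gcd(m,M)$. Hence $m=\rho^au$, where $u$ has no prime factor exceeding $z$. For a given $m$, there are $O(m)$ such primes $q$, since they divide $b^m-1$. They are all congruent to $1$ modulo $m$, so the sum of their reciprocals is $O((\log 2m)/m)$. As $\log2m\ll u^{1/\log z}\log z$, Mertens' estimates give
\[
Y_\rho\ll\frac{\log z}{z}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}\ll\frac{(\log z)^2}{z}.
\]
By \eqref{Tbound}, $\log T\ll\sum_\rho Y_\rho/\rho\ll(\log w)^3/w$, which tends to $0$.
\end{proof}

\section{Finishing the proof}

Take $k$, $F$ and $G$ from Lemma~\ref{may}, with $K$ to be specified. Let $0<\eta\le1/2$. Choose $w\ge4k^2/\eta$ so large that Lemma~\ref{rom} applies with $C=8k^3$.

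For $1\le j\le\ell$, let $\delta_j(n)$ be the base $b$ digit of $n$ in the place of value $g^j$. The \textit{star} of a positive integer $n$ is the set
\[
\mathcal N(n)=\{n+g^j:1\le j\le\ell,\ \delta_j(n)=0\}.
\]
Two elements of a star differ by the interchange of a $1$ and a $0$. Our goal is to show that almost every $p\in\mathcal P$ lies in many stars that contain more than $r$ elements of $\mathcal P$.

\subsection{The weights.}

Let $\bj=(j_1,\dots,j_k)$ run through the $k$-tuples of distinct elements of $\{1,\dots,\ell\}$. Put
\[
\lambda_\bj(n)=\Lambda_F(n+g^{j_1},\dots,n+g^{j_k})^2
\]
if $\gcd(n+g,W)=1$ and $\delta_{j_1}(n)=\dots=\delta_{j_k}(n)=0$, and put $\lambda_\bj(n)=0$ otherwise. Similarly, put
\[
v_\bj(y)=\Lambda_G(y-g^{j_1}+g^{j_2},\dots,y-g^{j_1}+g^{j_k})^2
\]
if $\delta_{j_1}(y)=1$ and $\delta_{j_2}(y)=\dots=\delta_{j_k}(y)=0$, and put $v_\bj(y)=0$ otherwise. For large $x$, a prime $p>\sqrt x$ is coprime to $W$ and has no divisor in $(1,R]$. Consequently,
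\begin{equation}\label{key}
v_\bj(p)=\lambda_\bj(p-g^{j_1})\qquad\text{if $p>\sqrt x$ and $\delta_{j_1}(p)=1$.}
\end{equation}
Define
\[
V_i(y)=\sum_{\bj:\ j_1=i}v_\bj(y),\qquad V(y)=\sum_{i=1}^\ell V_i(y),\qquad U=I(G)\,b^{-k}\beta^{k-1}\ell^k.
\]
Thus $V_i(p)$ is the weight that $p$ receives from the star of $p-g^i$, and $U\asymp\ell$ will be the typical value of $V(p)$. Finally, fix once and for all a function $f:\mathbb R\to\mathbb R$ of level $1$ with $f(0)=1$. Put $\nu(y)=\Lambda_f(y)^2$ if $\gcd(y,W)=1$, and $\nu(y)=0$ otherwise. Then $\nu\ge0$, and $\nu(p)=1$ for $p>\sqrt x$.

\begin{lemma}\label{mom}
There is a constant $C_1$, depending only on $b,k,F,\eta,w$, such that for all large $x$,
\begin{align}
\sum_{n\le x}\sum_\bj\lambda_\bj(n)&\le\frac{2k}{K}\,XU,\label{total}\\
\sum_{y\le x}\nu(y)\sum_{i=1}^\ell V_i(y)^2&\le\frac{C_1}{\ell}\,XU^2,\label{diag}\\
\sum_{y\le x}\nu(y)\big(V(y)-U\big)^2&\le4\eta I(f)\,XU^2.\label{var}
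\end{align}
\end{lemma}

\begin{proof}
We begin with three observations.

First, prescribing $t$ of the digits $\delta_j(n)$, and requiring either $\gcd(n,W)=1$ or $\gcd(n+g,W)=1$, selects exactly $Qb^{-t}\varphi(W)/W$ classes modulo $Q$. Indeed, these digits, the last digit, and the residue modulo $g-1$ can be chosen independently. When we sum Lemma~\ref{corr} over these classes, the factor $\beta^sx/Q$ becomes $b^{-t}\beta^{s-1}X$. Its coprimality hypothesis will always hold because $g^i\equiv g^j\pmod W$.

Second, since $g\ge3$, uniqueness of expansions in base $g$ shows that
\begin{equation}\label{sidon}
g^j-g^i=g^{j'}-g^{i'}\ne0\quad\Longrightarrow\quad i=i'\ \text{ and }\ j=j'.
\end{equation}

Third, for distinct indices $u_1,\dots,u_t\in\{1,\dots,\ell\}$, consider a set of one of the forms
\[
\mathcal H=\{g^{u_1},\dots,g^{u_t}\}\qquad(k\le t<2k),
\]
\[
\mathcal H=\{g^{u_a}-g^{u_1}:a\le k\}\cup\{g^{u_a}-g^{u_{k+1}}:a>k\}\qquad(t=2k).
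\]
In each case, we claim that
\begin{equation}\label{avg}
(1-\eta+o(1))\ell^t\le\sum_{u_1,\dots,u_t}\SG(\mathcal H)\le(1+\eta)\ell^t.
\end{equation}
The lower bound follows from \eqref{sing}. There are fewer than $2k^2$ pairs in $\mathcal H$. So, by \eqref{sing} and the inequality of arithmetic and geometric means, $\SG(\mathcal H)$ is at most the mean of $\psi(h'-h)^{8k^3}$ over these pairs. Each difference has the form $\pm(g^{u_a}-h_0)$ for some $a$, where $|h_0|\le x$ and $h_0$ depends only on the other indices. Summing first over $u_a$ by Lemma~\ref{rom} proves the upper bound. Note also that $\SG$ is invariant under translation.

By Lemma~\ref{corr} and \eqref{avg}, the left side of \eqref{total} is at most
\[
(1+\eta+o(1))\,I(F)\,b^{-k}\beta^{k-1}\ell^kX\le2XU\,\frac{I(F)}{I(G)}\le\frac{2k}{K}XU.
\]

For \eqref{diag}, consider $\bj$ and $\bj'$ with $j_1=j_1'$, involving $t$ distinct indices altogether, so that $k\le t<2k$. Drop the digit conditions in $\nu v_\bj v_{\bj'}$, and apply Lemma~\ref{corr} with $H=f\otimes f\otimes G\otimes G\otimes G\otimes G$ and one of a bounded number of maps $\sigma$. The set $\mathcal H$ consists of the $t$ shifts $g^u-g^{j_1}$, where $u$ occurs in $\bj$ or $\bj'$. We obtain
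\[
\sum_{y\le x}\nu(y)v_\bj(y)v_{\bj'}(y)\ll\SG(\mathcal H)\beta^{t-1}X.
\]
By \eqref{avg}, the sum over all such pairs is $\ll\sum_t\ell^t\beta^{t-1}X\ll\ell X$. Since $U\asymp\ell$, this proves \eqref{diag}.

Next consider pairs with $j_1\ne j_1'$. By \eqref{sidon}, the $2k-1$ shifts
\[
0,\qquad g^{j_a}-g^{j_1},\qquad g^{j'_a}-g^{j'_1}\qquad(2\le a\le k)
\]
are distinct, even if $\bj$ and $\bj'$ have entries in common. The last assertion of Lemma~\ref{corr} therefore applies with $H_0=f\otimes G\otimes G$, for which $I(H_0)=I(f)I(G)^2$. There are $O(\ell^{2k-1})$ pairs with a common entry. For these, drop the digit conditions and use $\SG(\mathcal H)\ll(\log L)^{8k^3}$, which follows from \eqref{sing} and the bound $\psi(h)\ll\log L$ for $0<|h|\le x$. They contribute $o(XU^2)$. For every other pair, exactly $2k$ digits are prescribed, and \eqref{avg} applies with $t=2k$. Adding \eqref{diag}, we find that
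\[
\sum_{y\le x}\nu(y)V(y)^2\le(1+\eta+o(1))\,I(f)XU^2.
\]
In the same way, with $H_0=f\otimes G$ and with $H_0=f$,
\[
\sum_{y\le x}\nu(y)V(y)\ge(1-\eta+o(1))\,I(f)XU,\qquad\sum_{y\le x}\nu(y)=(1+o(1))\,I(f)X.
\]
Expanding the square bounds the left side of \eqref{var} by $(3\eta+o(1))I(f)XU^2$.
\end{proof}

\subsection{Counting the exceptions.}

We now prove Theorem~\ref{dense}. Discard from $\mathcal P$ the $o(\pi(x))$ primes up to $\sqrt x$. Call $n$ \textit{rich} if $\mathcal N(n)$ contains more than $r$ elements of $\mathcal P$, and \textit{poor} otherwise. For $p\in\mathcal P$, let $\mathcal R(p)$ be the set of $i$ for which $\delta_i(p)=1$ and $p-g^i$ is rich. If $i\in\mathcal R(p)$, then the digit $\delta_i(p)$ can be interchanged with any one of at least $r$ zeros to give another element of $\mathcal P$. None of these is a leading zero, since $g^\ell<p$. As $\ell\asymp\log x$, it suffices to bound the size of
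\[
\mathcal E=\{p\in\mathcal P:|\mathcal R(p)|<\kappa\ell\}.
\]
We have
\begin{equation}\label{split}
|\mathcal E|\,U\le\sum_{p\in\mathcal E}|V(p)-U|+\sum_{p\in\mathcal E}\sum_{i\in\mathcal R(p)}V_i(p)+\sum_{p\in\mathcal P}\sum_{i\notin\mathcal R(p)}V_i(p).
\end{equation}
Since $|\mathcal E|\le\pi(x)\le X$, the Cauchy--Schwarz inequality and \eqref{var} bound the first sum by $2\sqrt{\eta I(f)}\,XU$. The second sum has at most $\kappa\ell X$ terms, so the same inequality and \eqref{diag} bound it by $\sqrt{\kappa C_1}\,XU$.

In the third sum, $V_i(p)=0$ unless $\delta_i(p)=1$. By \eqref{key}, the sum therefore equals
\[
\sum_{\substack{n\le x\\ n\text{ poor}}}\ \sum_{\bj:\ n+g^{j_1}\in\mathcal P}\lambda_\bj(n)
=\frac1k\sum_{\substack{n\le x\\ n\text{ poor}}}\sum_\bj\lambda_\bj(n)\,\#\{a:n+g^{j_a}\in\mathcal P\}.
\]
Here we used that $\lambda_\bj(n)$ is symmetric in the entries of $\bj$. If $\lambda_\bj(n)\ne0$, then every $n+g^{j_a}$ lies in $\mathcal N(n)$, so the last count is at most $r$ for poor $n$. By \eqref{total}, the third sum is at most $2rXU/K$. Thus \eqref{split} gives
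\[
|\mathcal E|\le\Big(\frac{2r}{K}+2\sqrt{\eta I(f)}+\sqrt{\kappa C_1}\Big)X.
\]
Choose $K$, then $\eta$, and lastly $\kappa$, so that each term in parentheses is at most $\varepsilon/100$. Since $X\sim20\pi(x)$, we get $|\mathcal E|+\pi(\sqrt x)\le\varepsilon\pi(x)$ for large $x$. This proves Theorem~\ref{dense}.

\subsection{The number of interchanges.}

The lower bound in Theorem~\ref{main} follows from Theorem~\ref{dense} with $r=1$, with $\varepsilon/2$ in place of $\varepsilon$, and with $\mathcal P$ the set of all primes up to $x$. Indeed, moving different digits $1$ gives different primes.

For the upper bound, an interchange of unequal digits of $p\le x$ adds a number $h=ab^i(b^t-1)$, where $0<|a|<b$, $0\le i\le2L$ and $1\le t\le2L$. The upper bound sieve \cite{hr} shows that $p+h$ is prime for $\ll xL^{-2}\prod_{q\mid h}(1+1/q)$ primes $p\le x$. Writing $\operatorname{ord}_d(b)$ for the order of $b$ modulo $d$, we obtain
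\[
\sum_{p\le x}D(p)\ll_b\frac xL\sum_{t\le2L}\ \sum_{d\mid b^t-1}\frac{\mu(d)^2}{d}
\le2x\sum_{\gcd(d,b)=1}\frac{\mu(d)^2}{d\operatorname{ord}_d(b)}\ll_b x,
\]
since the last series converges by Romanoff's theorem \cite{romanoff}. Hence $D(p)>c_2\log x$ for at most $\varepsilon\pi(x)/2$ primes $p\le x$, once $c_2$ is large. The proof of Theorem~\ref{main} is complete.

\section{Coverings in large bases}

This section is independent of Sections~2 and~3, and we reuse their letters. Suppose $m=p^au$ and $m'=p^{a'}u'$, where $p=P(m)=P(m')$ and $p\nmid uu'$. With $[u,u']$ denoting the least common multiple, put
\[
\theta(m,m')=\frac{2^{\omega([u,u'])}}{p^{a+a'}[u,u']}.
\]
For a nonnegative function $s$ on the positive integers, put
\[
\Sigma(s)=\sum_{\substack{m,m'>1\\ P(m)=P(m')}}s(m)s(m')\,\theta(m,m').
\]
The next lemma is a form of the distortion method of \cite{bbmst}, which J.~Klein, D.~Koukoulopoulos and S.~Lemieux \cite{kkl} adapted to repeated moduli.

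\begin{lemma}\label{dist}
If finitely many congruences with moduli greater than $1$ cover the integers, and the modulus $m$ occurs $s(m)$ times, then $\Sigma(s)\ge1/4$.
\end{lemma}

\begin{proof}
Let $N$ be the least common multiple of the moduli. We choose a random class $k$ modulo $N$, treating the prime powers $p^j\,\|\,N$ in increasing order of $p$. Given the earlier choices, let $\alpha_p$ be the proportion of classes modulo $p^j$ that would make $k$ satisfy a congruence whose modulus has largest prime factor $p$. If $\alpha_p\le1/2$, choose uniformly among the other classes. If not, choose uniformly among all classes.

Each class modulo $p^j$ has conditional probability at most $2p^{-j}$. So each class modulo a divisor $u$ of $N$ has probability at most $2^{\omega(u)}/u$. Also, $\alpha_p$ is at most the sum of $p^{-a}$ over those congruences, with modulus $p^au$ as above, that $k$ satisfies modulo $u$. Squaring and taking expectations gives $\sum_p\E\,\alpha_p^2\le\Sigma(s)$. If every $\alpha_p$ were at most $1/2$, then $k$ would be uncovered. Hence $\sum_p\alpha_p^2>1/4$ for every outcome, and the lemma follows.
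\end{proof}

\begin{lemma}\label{conv}
For $s_0(m)=\exp(\sqrt{\log m}\,)$, we have $\Sigma(s_0)<\infty$.
\end{lemma}

\begin{proof}
Fix $p$, and let $\eta=1/(4+\log p)$. From $\sqrt{\log m}\le\eta\log m+1/(4\eta)$, we get $s_0(m)\le e\,p^{1/4}m^\eta$. Since $uu'\le[u,u']^2$, the terms with $P(m)=p$ contribute at most
\[
e^2p^{1/2}\Big(\sum_{a\ge1}p^{-a(1-\eta)}\Big)^2\prod_{q<p}\Big(1+2\sum_{j\ge1}(2j+1)q^{-j(1-2\eta)}\Big).
\]
For $q\le p$, we have $q^{2\eta}\le\min(e^2,\sqrt q)$. So the sum over $a$ is $O(1/p)$, and each factor of the product is $1+O(1/q)$. The contribution is $\ll p^{-3/2}(\log 2p)^{O(1)}$, which is summable over $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Suppose that $b$ is large and that the conclusion fails. The idea is to choose the digit $d$ at random, so that few primes of small order are of any use for it. Let $y=(\log b)/3$, and let $\Pi\le4^y$ be the product of the primes up to $y$. Then $T=\lfloor(b-1)/\Pi\rfloor\ge\sqrt b$. Take $d=\Pi t$, with $t$ uniform on $\{1,\dots,T\}$.

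A prime dividing both $A$ and $b\Pi$ does not divide $B+db^k$ for any $k\ge1$. Among the other prime divisors of $A$, let $\mathcal Q_m$ be the set of those modulo which $b$ has order $m$. Call $q\in\mathcal Q_m$ \textit{active} if it divides $B+db^k$ for some $k$. These $k$ then form one class modulo $m$. Let $s(m)$ be the number of active primes in $\mathcal Q_m$. For every $t$, the classes of the active primes cover all large integers, and hence all integers. By Lemma~\ref{dist},
\begin{equation}\label{must}
s(1)+4\Sigma(s)\ge1.
\end{equation}

The primes in $\mathcal Q_m$ exceed $y$ and divide $b^m-1$, so $|\mathcal Q_m|\le3my/\log y$. They are congruent to $1$ modulo $m$, so the least exceeds $m$ and the $(j+1)$st exceeds $y+jm$. It follows that
\[
\sigma_m:=\sum_{q\in\mathcal Q_m}\frac mq\le\min\Big(\frac{3m^2}{\log y},\ 1+\log(1+3m^2)\Big).
\]
A prime $q\in\mathcal Q_m$ is active exactly when $t$ lies in one of $m$ classes modulo $q$. A class modulo $n$ contains $t$ with probability at most $1/n+1/T$. Applying this to single primes and to pairs of primes, we obtain
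\[
\E\,s(m)^2\le\sigma_m+\sigma_m^2+\frac{m^2|\mathcal Q_m|^2}{T}.
\]
For $m\le b^{1/10}$, the last term is at most $b^{-1/10}(\log b)^2$. For $m>b^{1/10}$, our assumption gives $s(m)\le s_0(m)$.

Thus $\E\,s(m)^2\le\tau_b(m)^2$ for a nonnegative function $\tau_b$, independent of $A$ and $B$, such that $\tau_b(m)\ll s_0(m)$ with an absolute constant and $\tau_b(m)\to0$ as $b\to\infty$ for each fixed $m$. By the Cauchy--Schwarz inequality, the left side of \eqref{must} has expectation at most $\tau_b(1)+4\Sigma(\tau_b)$. This tends to $0$ by Lemma~\ref{conv} and dominated convergence, contradicting \eqref{must} for large $b$.
\end{proof}

We end by showing that a proof that some base has no widely digitally delicate primes must say something about factorizations. Suppose that
\begin{equation}\label{fermat}
\sum_{n\ge0}\frac{\omega(b^{2^n}+1)}{2^n}=\infty.
\end{equation}
The order of $b$ modulo a prime $q>b$ dividing $b^{2^n}+1$ is $2^{n+1}$. So there are disjoint finite sets of such primes, one for each $d$ with $0<|d|<b$, in each of which the reciprocals of the orders have sum at least $1$. Powers of $2$ with reciprocal sum at least $1$ are the moduli of a covering: take them in nondecreasing order, and choose disjoint classes until nothing is left. If $q$ corresponds to the class $k\equiv a$ in the covering for $d$, impose $B\equiv-db^a\pmod q$. Let $A$ be the product of all the primes used. Then $\gcd(A,B)=1$, and $\gcd(B+db^k,A)>1$ for all these $d$ and all $k\ge0$. Hence every prime $p\le x$ with $p\equiv B\pmod A$ is widely digitally delicate, except possibly the $O(\log x)$ primes for which a digit change gives a number not exceeding $A$.

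A negative answer in base $b$ would therefore disprove \eqref{fermat}. We expect \eqref{fermat} to be false, but the elementary bound $\omega(b^{2^n}+1)\ll_b2^n/n$ is not strong enough to show this.

\end{document}
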